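# Approximating maximum agreement forests: ratio 3/2 + ε for TBR distance, and a tight threshold of 2 for many trees

Claude

*Autonomous unpublished manuscript*

## Abstract

For every ε > 0 we give a deterministic polynomial-time algorithm that approximates the maximum agreement forest of t binary phylogenetic trees, rooted or unrooted, within 2 − 1/(2t−2) + ε. For two trees this gives ratio 3/2 + ε for the TBR distance (previously 3) and for the rooted SPR distance (previously 2). For arbitrarily many trees it gives 2 + ε (previously 4 for unrooted and 3 for rooted trees). We also show that a constant ratio below 2 for arbitrarily many trees would give a constant ratio below 2 for Vertex Cover. The algorithm turns the dual update of Schalekamp, van Zuylen and van der Ster into a family of cutting planes.

## 1. Introduction

### The problem

Let $T_1,\dots,T_t$, with $t\ge2$, be trees on a common leaf set $X$ of size $n\ge 3$, with all internal vertices of degree 3. For nonempty $A\subseteq X$, let $T_i[A]$ be the minimal subtree containing $A$. Let $T_i|A$ be this subtree with its degree-2 vertices suppressed. Isomorphisms always preserve leaf labels.

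- In the **unrooted** problem, $A$ is *compatible* if all the trees $T_i|A$ are isomorphic.
- In the **rooted** problem, a distinguished leaf $\rho\in X$ marks the root, and $A$ is *compatible* if all the trees $T_i|(A\cup\{\rho\})$ are isomorphic.

An *agreement forest* of $Y\subseteq X$ is a partition $F$ of $Y$ into compatible blocks such that, for each $i$, the subtrees $T_i[A]$, $A\in F$, are vertex-disjoint. Its *cost* is $|F|-1$. The maximum agreement forest problem (MAF) asks for an agreement forest of $X$ of minimum cost, denoted OPT.

For $t=2$, OPT is the tree bisection and reconnection (TBR) distance in the unrooted case [1]. It is the rooted subtree prune and regraft (rSPR) distance in the rooted case [2].

### Previous and new results

| Input | Best previous ratio | This paper |
|---|---|---|
| Two unrooted trees (TBR) | 3: Whidden and Zeh [16] | 3/2 + ε |
| $t$ unrooted trees | 4: Chen, Shi and Wang [4]; Dempsey et al. [6] | 2 − 1/(2t−2) + ε |
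| $t$ rooted trees | 3: Chen, Shi and Wang [4] | 2 − 1/(2t−2) + ε |
| Two rooted trees (rSPR) | 2: Schalekamp et al. [13, 11]; Chen, Harada and Wang [5] | 3/2 + ε |

For a November 2026 account of the two-tree rooted case, see [14].

Dempsey, van Iersel, Jones and Zeh [6] raise the problem of finding a 2-approximation for TBR distance, or any ratio below 3. They prove that the quartet relaxation cannot give one, since its integrality gap tends to 4. They suggest looking for an analogue of the relaxation in [11]. Our main theorem solves this problem.

**Theorem 1.** For every $\varepsilon>0$, a deterministic algorithm running in time $2^{O(1/\varepsilon)}\,\mathrm{poly}(n,t)$ finds an agreement forest of cost at most
$$\Bigl(2-\frac1{2t-2}+\varepsilon\Bigr)\mathrm{OPT},$$
in both the rooted and the unrooted problem.

**Theorem 2.** Suppose rooted or unrooted MAF, with $t$ part of the input, has a polynomial-time $r$-approximation for a constant $r$. Then Vertex Cover has a polynomial-time $(r+\delta)$-approximation for every $\delta>0$.

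Under the Unique Games Conjecture, it is NP-hard to approximate Vertex Cover within any constant below 2 [10]. Under that conjecture, then, **the approximation threshold of MAF on arbitrarily many binary trees is exactly 2**. A recent preprint [12] announces the same NP-hardness for Vertex Cover without the conjecture. I have not checked its proof; if it is correct, the threshold rests only on P ≠ NP.

### Method and credits

The starting point is the dual analysis of Schalekamp, van Zuylen and van der Ster [13]. They maintain a partition of the leaves together with prices on tree vertices. When a part is split along an edge, every compatible set meeting both halves passes through an end of that edge. A charge on this one vertex therefore pays for the split.

We express this argument as linear inequalities and strengthen it in two ways:

1. Each inequality is local to a subtree of $T_1$, and each vertex of the other trees shares its unit capacity among the parts that want to use it.
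2. The inequality bounds the exact optimum of the local problem after splitting, rather than just the number of parts.

To round a fractional solution, we cut $T_1$ into regions of fractional cost $O(1/\varepsilon)$. We split the regions until they no longer interfere with each other, and then solve each by a bounded search.

Several tools are borrowed. Cutting $T_1$ bottom-up by LP weight appears in [6]. The search in Section 4 adapts standard branching rules [8, 15, 16]. Favouring one colour class of a conflict graph follows Hochbaum's Vertex Cover algorithm [9]. Using a failed rounding as a separation oracle is the round-or-cut method [3].

## 2. Sides and cells

A *side* is the set $H$ of leaves in one component of $T_i-e$, for some tree $T_i$ and edge $e$. It *splits* $A$ if both $A\cap H$ and $A\setminus H$ are nonempty. This is equivalent to $e\in T_i[A]$.

We use four elementary facts.

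- **(F1)** Restricting an agreement forest to a subset of its leaves gives an agreement forest of that subset.
- **(F2)** A side splits at most one block of an agreement forest, because at most one block uses its edge.
- **(F3)** If a side $H$ splits a compatible set $A$, then every $T_j$ has an edge separating $A\cap H$ from $A\setminus H$, because the trees $T_j|A$ are isomorphic. Hence replacing a block $A$ of an agreement forest by these two sets gives an agreement forest.
- **(F4)** An agreement forest $F$ of $X$ is the partition of $X$ obtained by deleting some $|F|-1$ edges of $T_1$. To see this, grow the disjoint subtrees $T_1[A]$ until they cover all vertices.

Let $\Omega=X^3$, with repeated entries allowed. The *median* $\mathrm{med}_i(p)$ of $p\in\Omega$ is the unique vertex of $T_i$ on all three paths between entries of $p$. For a side $H$, put
$$\widehat H=\{p\in\Omega:\text{ at least two entries of }p\text{ lie in }H\}.$$
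The sets $\widehat H$ and $\widehat{X\setminus H}$ partition $\Omega$. If $H$ comes from a component of $T_i-e$, then $p\in\widehat H$ exactly when $\mathrm{med}_i(p)$ lies in that component.

A *cell* is an intersection of sets $\widehat H$, where the sides may come from different trees. The empty intersection is $\Omega$. The *leaf set* of a cell $Z$ is
$$X(Z)=\{a\in X:(a,a,a)\in Z\}.$$
Thus $X(Z\cap\widehat H)=X(Z)\cap H$.

For a subtree $S$ of $T_1$, put
$$X_S=X\cap V(S),\qquad Z_S=\{p\in\Omega:\mathrm{med}_1(p)\in V(S)\}.$$
Then $Z_S$ is a cell, defined by the edges leaving $S$, and $X(Z_S)=X_S$. Vertex-disjoint subtrees give disjoint cells.

The next lemma shows that a single triple can record a block's use of a vertex, however the block is later split. We take $T_i[\emptyset]$ to be empty.

**Lemma 3.** Let $A$ be compatible and let $u$ be a vertex of $T_i[A]$. There is $p\in A^3$ such that, for every cell $Z$,
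$$u\in T_i[A\cap X(Z)]\quad\Longrightarrow\quad p\in Z.$$

*Proof.* If $u$ is in $A$ or has degree 3 in $T_i[A]$, put $u'=u$. Otherwise $u$ has degree 2 in $T_i[A]$. In that case walk from $u$ within $T_i[A]$ to the first vertex $u'$ whose degree is not 2. In either case, for every $B\subseteq A$, if $u\in T_i[B]$ then $u'\in T_i[B]$.

Since $u'$ is in $A$ or has degree 3 in $T_i[A]$, we can choose $p\in A^3$ with $\mathrm{med}_i(p)=u'$.

Suppose $u\in T_i[A\cap X(Z)]$, and let $\widehat H$ be one of the sets whose intersection is $Z$. Then $X(Z)\subseteq H$, so $u'\in T_i[A\cap H]$. If $A\subseteq H$, clearly $p\in\widehat H$.

Otherwise (F3) gives an edge $g$ of $T_i$ separating $A\cap H$ from $A\setminus H$. The median $u'$ lies in the component of $T_i-g$ containing $A\cap H$. So at least two entries of $p$ lie in that component. These entries belong to $A$, and hence to $H$. Again $p\in\widehat H$. ∎

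## 3. The relaxation

Let $U$ be the disjoint union of the vertex sets of $T_2,\dots,T_t$.

Let $S$ be a subtree of $T_1$ with $X_S\ne\emptyset$. A *splitting tree* $\sigma$ for $S$ is a rooted binary tree whose nodes are cells and whose root is $Z_S$. At each inner node $Z$ it specifies

- an edge $e_Z$ of $T_i[X(Z)]$ for some $i\ge2$, and
- an end $u_Z\in U$ of $e_Z$.

The children of $Z$ are $Z\cap\widehat{H_Z}$ and $Z\setminus\widehat{H_Z}$, where $H_Z$ is a side of $e_Z$.

Both children have nonempty leaf sets. So the leaf sets of the terminal nodes form a partition $\mathcal P_\sigma$ of $X_S$, and $\sigma$ has $|\mathcal P_\sigma|-1<n$ inner nodes. Define
$$f(\sigma)=\min\{|G|: G\text{ is an agreement forest of }X_S\text{ that refines }\mathcal P_\sigma\}.$$
The partition into singletons shows that the minimum exists. We write $\wedge$ for the common refinement of two partitions.

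**Lemma 4.** If $Q$ is an agreement forest of $X_S$, then so is $Q\wedge\mathcal P_\sigma$. Moreover, $|Q\wedge\mathcal P_\sigma|-|Q|$ equals the number of inner nodes $Z$ for which $H_Z$ splits $A\cap X(Z)$ for some $A\in Q$.

*Proof.* Start with $Q$ and process the inner nodes, parents before children. At node $Z$, divide the current blocks contained in $X(Z)$ according to $H_Z$. These blocks are the nonempty sets $A\cap X(Z)$ with $A\in Q$. By (F2) at most one of them is split, and by (F3) the result is again an agreement forest. The final partition is $Q\wedge\mathcal P_\sigma$. ∎

The relaxation has variables $c_e$ for $e\in E(T_1)$, and $w_{u,p}$ for $u\in U$ and $p\in\Omega$. Write
$$c(S)=\sum_{e\in E(S)}c_e,\qquad w(u,Z)=\sum_{p\in Z}w_{u,p}.$$
For an integer $k\ge0$, let $P_k$ be the polytope defined by
$$0\le c_e\le1,\qquad c(T_1)\le k,\qquad w_{u,p}\ge0,\qquad w(u,\Omega)\le1 \tag{1}$$
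and, for every $S$ and every splitting tree $\sigma$ for $S$,
$$f(\sigma)\ \le\ 1+c(S)+\sum_{Z\text{ inner in }\sigma}w(u_Z,Z). \tag{2}$$

**Lemma 5.** If $k\ge\mathrm{OPT}$, then $P_k\neq\emptyset$.

*Proof.* Let $F$ be an optimal forest, and let $c$ be the indicator vector of the edge set given by (F4). Each vertex $u$ of $T_i$, $i\ge2$, lies in $T_i[A]$ for at most one $A\in F$. If there is such an $A$, set $w_{u,p}=1$ for the triple $p$ given by Lemma 3. Set all other $w$-variables to 0. Then (1) holds.

Fix $S$ and $\sigma$, and let $Q$ be the restriction of $F$ to $X_S$. It is an agreement forest by (F1). Deleting the edges with $c_e=1$ divides $S$ into $1+c(S)$ components, so $|Q|\le1+c(S)$.

Suppose an inner node $Z$, with $e_Z$ in $T_i$, is counted in Lemma 4. Then $e_Z$, and hence $u_Z$, lies in $T_i[A\cap X(Z)]$ for some $A\in F$. Lemma 3 gives $w(u_Z,Z)=1$.

Thus $|Q\wedge\mathcal P_\sigma|$ is at most the right side of (2). Since $Q\wedge\mathcal P_\sigma$ is an agreement forest refining $\mathcal P_\sigma$, inequality (2) follows. ∎

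## 4. Solving a small region

**Lemma 6.** Given a splitting tree $\sigma$ for $S$ and an integer $b\ge1$, in time $4^b\,\mathrm{poly}(n,t)$ we can either find an agreement forest of $X_S$ that refines $\mathcal P_\sigma$ and has at most $b$ blocks, or conclude that $f(\sigma)>b$.

*Proof.* We search over partitions $Q$ of $X_S$ whose blocks have disjoint subtrees in $T_1$, starting from $Q=\{X_S\}$.

- If $|Q|>b$, abandon the branch.
- If $Q$ is an agreement forest, compute $Q\wedge\mathcal P_\sigma$, which is an agreement forest by Lemma 4. Return it if it has at most $b$ blocks, and otherwise abandon the branch.
- In the remaining case, branch into at most four partitions, each obtained by splitting one block of $Q$ along an edge of $T_1$. Choose them so that every agreement forest refining $Q$ refines at least one of them.

The search has depth at most $b$. If a desired forest $G$ exists, some branch ends at an agreement forest $Q$ that $G$ refines. Then $G$ also refines $Q\wedge\mathcal P_\sigma$, so the search succeeds.

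It remains to construct the branches. Let $G$ be any agreement forest refining $Q$. For $\emptyset\ne D\subsetneq A\in Q$, say that $G$ *detaches* $D$ if no block of $G$ meets both $D$ and $A\setminus D$.

*Case 1: all blocks of $Q$ are compatible.* Then the subtrees of two blocks $A,B$ share a vertex in some $T_i$. This vertex is internal, and each subtree uses at least two of its three edges. So the subtrees share an edge. Let $H$ be a side of that edge.

By (F2), $G$ detaches $A\cap H$ or $B\cap H$. By (F3), both splits can be made along edges of $T_1$. Branch on these two splits.

*Case 2: some block $A$ is not compatible.* In the rooted problem let $z=\rho$. In the unrooted problem let $z$ be any element of $A$. Put $A^+=A\cup\{z\}$, and choose $i$ with $T_1|A^+\not\cong T_i|A^+$.

A *cherry* is a pair of leaves with a common neighbour. While the two restricted trees have a common cherry not containing $z$, contract it to a single leaf in both. The reduced trees remain non-isomorphic, so they have at least four leaves. The reduced $T_i$ therefore has two disjoint cherries, one of which, say $\{x,y\}$, avoids $z$. This pair is not a cherry of the reduced $T_1$.

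Let $D_x,D_y\subseteq A$ be the sets of original leaves represented by $x,y$. At least two subtrees hang off the $x$–$y$ path in the reduced $T_1$. Choose two of them, with original leaf sets $D_1$ and $D_2$, such that $z\in D_2$. Branch on splitting off one of
$$D_x,\quad D_y,\quad D_1,\quad\text{and, in the unrooted problem only, }D_2 .$$
Each of these splits $A$ along an edge of $T_1$.

Suppose $G$ detaches none of these sets. Consider a block meeting both $D_x$ and $A\setminus D_x$. Its subtree in $T_i$ contains the vertex corresponding to the common neighbour of $x$ and $y$. The same holds for $D_y$. Hence a single block $L\in G$ contains leaves $x'\in D_x$ and $y'\in D_y$.

The subtree $T_1[L]$ contains the vertices at which $D_1$ and $D_2$ attach to the $x$–$y$ path. So any block meeting both $D_j$ and $A\setminus D_j$, for $j\in\{1,2\}$, must be $L$. Thus $L$ contains some $d_1\in D_1$. In the unrooted problem it also contains some $d_2\in D_2$. In the rooted problem put $d_2=\rho$.

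In $T_i$ an edge separates $\{x',y'\}$ from $\{d_1,d_2\}$. In $T_1$ no edge does, because $d_1$ and $d_2$ attach to the $x'$–$y'$ path at different vertices. This contradicts the compatibility of $L$. ∎

## 5. Rounding

Set
$$q=2t-2,\qquad \alpha=1-\frac1q\ \ge\ \frac12,\qquad K=\lceil1/\varepsilon\rceil .$$

**Proposition 7.** Given a rational point $(c,w)$ satisfying (1), we can find one of the following:

- an agreement forest of $X$ of cost at most $(1+\alpha+1/K)\,k$; or
- an inequality, with integer coefficients of absolute value at most $n$, that is valid for $P_k$ and violated by $(c,w)$.

The running time is $2^{O(K)}$ times a polynomial in $n$, $t$ and the encoding length of $(c,w)$.

The proof consists of five steps.

### Step 1: Cut $T_1$ into regions

Root $T_1$ at a leaf and visit its non-root vertices bottom-up. At a vertex $v$, if the component currently hanging below $v$ has $c$-weight at least $K$, delete the edge from $v$ to its parent.

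Each child still attached to $v$ contributes less than $K+1$ to this weight, including its edge to $v$. So every final component has weight less than $2K+2$. Each deletion detaches a new component of weight at least $K$, so there are at most $k/K$ deletions.

The components that contain an element of $X$ are the *regions*. If there are $m$ regions, then
$$m-1\le k/K,\qquad c(S)<2K+2\ \text{ for every region }S. \tag{3}$$
The cells $Z_S$ of the regions are disjoint, and the sets $X_S$ partition $X$.

### Step 2: Split each region greedily

For a cell $Z$ with $|X(Z)|\ge2$, define
$$\lambda(Z)=\min\{w(u,Z):\ i\ge2,\ u\text{ a vertex of }T_i[X(Z)]\}\in[0,1].$$
If $|X(Z)|=1$, put $\lambda(Z)=\infty$.

For each region $S$, build a splitting tree $\sigma^*_S$ as follows. At a node $Z$ with $|X(Z)|\ge 2$, let $u_Z$ attain the minimum, and let $e_Z$ be any edge at $u_Z$ in the corresponding subtree $T_i[X(Z)]$. Continue until all leaf sets are singletons.

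This tree has $|X_S|-1$ inner nodes, and $f(\sigma_S^*)=|X_S|$. So (2) for $\sigma^*_S$ reads
$$\sum_{Z\text{ inner in }\sigma^*_S}\bigl(1-\lambda(Z)\bigr)\le c(S). \tag{4}$$
If this fails for some region, return that instance of (2). From now on, assume (4) holds for every region.

### Step 3: Colour the conflicts

Call a node $Z$ of some $\sigma_S^*$ a *core* if $\lambda(Z)>1/3$ and all its proper ancestors have $\lambda\le1/3$. Every path from a root to a terminal node contains exactly one core. Distinct cores, over all regions, are disjoint subsets of $\Omega$.

For $i\ge2$, let $\Gamma_i$ be the graph on all cores in which $Z$ and $Z'$ are adjacent when $T_i[X(Z)]$ and $T_i[X(Z')]$ share a vertex. Let $\Gamma=\Gamma_2\cup\dots\cup\Gamma_t$.

**Claim 8.** Each $\Gamma_i$ is a forest, and $\Gamma$ can be properly coloured with $q$ colours in polynomial time.

*Proof.* A core with a single leaf is isolated, because a leaf $a$ lies in $T_i[B]$ only if $a\in B$. Every other core $Z$ has $w(u,Z)>1/3$ at every vertex $u$ of $T_i[X(Z)]$. Since cores are disjoint and $w(u,\Omega)\le1$, each vertex of $T_i$ lies in the subtrees of at most two cores.

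Root $T_i$ arbitrarily. In any nonempty set of cores, choose one whose subtree has the deepest top vertex $v$. Every subtree from the set that meets this subtree must contain $v$. So the chosen core has at most one neighbour in the set. Hence $\Gamma_i$ has no cycle.

A subgraph of $\Gamma$ with $s$ vertices therefore has at most $(t-1)(s-1)$ edges, and so has a vertex of degree at most $q-1$. Remove such vertices one at a time, and colour greedily in reverse order. ∎

Fix such a colouring.

### Step 4: Truncate the splitting trees

Take a colour $\gamma$ and a number $\theta\in[1/3,1/2]$. Give each core of colour $\gamma$ the *threshold* $\theta$, and every other core the threshold $1-\theta$. Descendants of a core inherit its threshold.

Obtain $\sigma_S$ from $\sigma_S^*$ by stopping each path from the root at the first node, at or below a core, whose value of $\lambda$ exceeds its threshold. Such a node exists because the terminal nodes of $\sigma_S^*$ have $\lambda=\infty$. Define the *price*
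$$\pi_S=\sum_{Z\text{ inner in }\sigma_S}\lambda(Z)=\sum_{Z\text{ inner in }\sigma_S}w(u_Z,Z).$$

**Claim 9.** Let $Z$ and $Z'$ be terminal nodes of $\sigma_S$ and $\sigma_{S'}$, where $S\ne S'$. Then $T_i[X(Z)]$ and $T_i[X(Z')]$ are vertex-disjoint for every $i$.

*Proof.* For $i=1$, the two subtrees lie in the disjoint regions $S$ and $S'$.

Suppose they share a vertex $u$ for some $i\ge2$. Then neither leaf set is a singleton. The cores at or above $Z$ and $Z'$ are distinct and adjacent in $\Gamma$, so at most one of them has colour $\gamma$. As $\theta\le1/2$, their thresholds sum to at least 1. Therefore
$$w(u,Z)+w(u,Z')\ge\lambda(Z)+\lambda(Z')>1.$$
Since $Z\cap Z'=\emptyset$, this contradicts (1). ∎

**Claim 10.** In polynomial time we can choose $\gamma$ and $\theta$ so that $\sum_S\pi_S\le\alpha k$.

*Proof.* Choose $\gamma$ uniformly from the $q$ colours. Independently, choose $\theta$ with
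$$\Pr[\theta\ge s]=\min\Bigl\{1,\ (q-1)\frac{1-2s}{s}\Bigr\}\qquad(0<s\le1/2).$$
The right side is continuous and nonincreasing. It equals 1 for $s\le1/3$ and 0 for $s=1/2$. So it defines a distribution on $[1/3,1/2]$ with no atoms.

Fix an inner node $Z$ of $\sigma_S^*$. Write $\lambda=\lambda(Z)$, and let $\beta$ be the probability that $Z$ is an inner node of $\sigma_S$. We show that
$$\lambda\beta\le\alpha(1-\lambda). \tag{5}$$

If $\lambda\le1/3$, then $\lambda\le(1-\lambda)/2\le\alpha(1-\lambda)$, and (5) holds.

Otherwise $Z$ lies at or below a core, and it can be inner in $\sigma_S$ only if its threshold is at least $\lambda$. That threshold is $\theta$ with probability $1/q$ and $1-\theta$ with probability $\alpha$.

- If $1/3<\lambda\le1/2$, then
$$\beta\le\alpha+\frac1q\,(q-1)\frac{1-2\lambda}{\lambda}=\alpha\,\frac{1-\lambda}{\lambda}.$$
- If $1/2<\lambda<1$, then $(q-1)/(1-\lambda)\ge1/\lambda$, so
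$$\beta\le\alpha\Pr[\theta\le1-\lambda]
=\alpha\max\Bigl\{0,\ 1-(q-1)\frac{2\lambda-1}{1-\lambda}\Bigr\}
\le\alpha\Bigl(1-\frac{2\lambda-1}{\lambda}\Bigr)=\alpha\,\frac{1-\lambda}{\lambda}.$$
- If $\lambda=1$, then $\beta=0$.

This proves (5). Summing over all inner nodes and applying (4),
$$\mathbb E\sum_S\pi_S\le\alpha\sum_S c(S)\le\alpha k.$$

For fixed $\gamma$, the trees $\sigma_S$ change only when $\theta$ reaches or passes one of the $O(n)$ values $\lambda(Z)$ or $1-\lambda(Z)$. List those values that lie in $[1/3,1/2]$, together with $1/3$ and $1/2$. Try every $\gamma$ with every listed value and every midpoint of consecutive listed values. This covers all outcomes, so the best choice is at least as good as the expectation. ∎

### Step 5: Solve the regions

Fix the choice from Claim 10. Every inner node of $\sigma_S$ has $\lambda\le2/3$, and hence $\lambda\le2(1-\lambda)$. All terms in (4) are nonnegative, so $\pi_S\le2c(S)$. By (3),
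$$b_S:=\lfloor1+c(S)+\pi_S\rfloor\le6K+6.$$
Apply Lemma 6 to $\sigma_S$ and $b_S$ for each region. This takes time $2^{O(K)}\mathrm{poly}(n,t)$.

Suppose some call reports $f(\sigma_S)>b_S$. Treat $b_S$ and $\sigma_S$ as fixed. By (2), the inequality
$$b_S\le c(S)+\sum_{Z\text{ inner in }\sigma_S}w(u_Z,Z)$$
is valid for $P_k$. The current point violates it, because $b_S>c(S)+\pi_S$. Its coefficients are integers bounded by $n$, since $b_S<f(\sigma_S)\le n$ and $\sigma_S$ has fewer than $n$ inner nodes. Return this inequality.

Otherwise, for each region we obtain an agreement forest $F_S$ of $X_S$ that refines $\mathcal P_{\sigma_S}$ and has at most $b_S$ blocks. Let $F=\bigcup_S F_S$.

Every block of $F$ is compatible. Blocks from the same region have disjoint subtrees in every $T_i$, since $F_S$ is an agreement forest. Blocks from different regions have disjoint subtrees by Claim 9. So $F$ is an agreement forest of $X$. By (3) and Claim 10,
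$$|F|-1\le(m-1)+\sum_Sc(S)+\sum_S\pi_S\le\Bigl(\frac1K+1+\alpha\Bigr)k.$$
This proves Proposition 7. ∎

## 6. Proof of Theorem 1

We use the following form of the ellipsoid method [7, Theorem 6.4.1]. Let $P\subseteq\mathbb R^d$ be a polyhedron defined by rational inequalities, each of encoding length at most $\varphi$. Given a strong separation oracle for $P$, one can find a point of $P$, or conclude that $P$ is empty, in oracle-polynomial time in $d$ and $\varphi$.

For $P_k$ with $k<n$, we have $d=O(tn^4)$, and all coefficients are integers of absolute value at most $n$.

Run this method for $k=0,1,2,\dots$, answering each query $(c,w)$ as follows.

1. If the point violates a constraint in (1), return that constraint.
2. Otherwise apply Proposition 7. If it produces an inequality, return the inequality. If it produces a forest, output the forest and stop the whole algorithm.

Until a forest is output, every answer is a correct answer of a separation oracle for $P_k$. So each run makes polynomially many queries, each of polynomial encoding length.

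If a run ends by finding a point of $P_k$, apply Proposition 7 to that point. No valid inequality is violated there, so we obtain a forest.

The algorithm therefore moves past $k$ only if $P_k$ is empty. By Lemma 5 it stops at some $k\le\mathrm{OPT}<n$. Its output has cost at most
$$\Bigl(1+\alpha+\frac1K\Bigr)k\le\Bigl(2-\frac1{2t-2}+\varepsilon\Bigr)\mathrm{OPT}.$$
The total running time is $2^{O(1/\varepsilon)}\mathrm{poly}(n,t)$. ∎

## 7. Proof of Theorem 2

Let $G=(V,E)$ be a graph with $N$ vertices and minimum vertex cover size $\tau\ge1$. Partition $E$ into matchings $M_2,\dots,M_t$; single edges will do. Fix an integer $s\ge2$, and put
$$X=\{\rho\}\cup(V\times\{1,\dots,s\}),\qquad X_v=\{v\}\times\{1,\dots,s\}.$$

An ordering of $X$ defines a *caterpillar*: the binary tree whose sides are the singletons, the nonempty proper prefixes of the ordering, and their complements. Each $T_i$ is the caterpillar of an ordering that starts with $\rho$ and continues with a list of segments.

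- For $T_1$, there is one segment $(v,1),\dots,(v,s)$ for each $v\in V$.
- For $T_i$ with $i\ge2$, each edge $uv\in M_i$ gives the interleaved segment
$$(u,1),(v,1),(u,2),(v,2),\dots,(u,s),(v,s).$$
Each vertex $v$ not covered by $M_i$ gives the segment $(v,1),\dots,(v,s)$.

The next two arguments apply to both the rooted and the unrooted problem.

**From a cover to a forest.** Let $W$ be a minimum vertex cover. Take $X_v$ as a block for each $v\notin W$, and make every other leaf a singleton.

Each set $X_v\cup\{\rho\}$ appears in the same order in all the orderings, so $X_v$ is compatible. Since $V\setminus W$ is independent, distinct non-singleton blocks lie in distinct segments of every ordering. A prefix separates any two of them, so their subtrees are disjoint. Hence
$$\mathrm{OPT}\le s\tau+N.$$

**From a forest to a cover.** Take an agreement forest of cost $k$. Refine it successively by the $N$ prefixes of the first ordering that end just before a segment. By (F2) and (F3), the result is an agreement forest consisting of $\{\rho\}$ and at most $k+N$ other blocks. Each of these other blocks lies within one $X_v$.

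For $1\le j\le s$, put
$$W_j=\{v\in V:(v,j)\text{ has the largest second coordinate in its block}\}.$$
Then $\sum_j|W_j|\le k+N$.

Each $W_j$ is a vertex cover. Indeed, suppose $uv\in M_i$ and $u,v\notin W_j$. Consider the prefix of the $i$th ordering that ends with $(u,j),(v,j)$. It splits both the block containing $(u,j)$ and the block containing $(v,j)$. These blocks are distinct, which contradicts (F2).

So the smallest $W_j$ is a vertex cover of size at most $(k+N)/s$.

**Conclusion.** Choose $s=\max\{2,\lceil(r+1)N/\delta\rceil\}$. The instance has polynomial size. An $r$-approximation for MAF yields a vertex cover of size at most
$$\frac{r(s\tau+N)+N}{s}\le r\tau+\delta\le(r+\delta)\tau .\qquad∎$$

## 8. Scope

The improvement is in the approximation ratio. Our algorithm uses the ellipsoid method and is much slower than the linear-time 3-approximation of [16] and the quadratic-time 2-approximation of [11].

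Theorem 1 gives a ratio strictly below 2 for every fixed $t$, but we do not claim that these ratios, including 3/2, are optimal. For unbounded $t$ we obtain every constant above 2, and we do not decide whether 2 itself is attainable. All results concern binary trees.
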